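\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mres}{\,\llcorner\,}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\newcommand{\heading}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fav}{Fav}

\title[Griffith minimizers without interpenetration]{Partial regularity for planar Griffith minimizers under the non-interpenetration constraint}
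\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the crack of a planar Griffith almost-minimizer subject to the non-interpenetration constraint is a $C^{1,\gamma}$ curve outside a closed set of zero length. Nothing is assumed on its topology or on the contact zone. The constraint forbids the usual competitors, and we replace them with a curve which follows the jump of the displacement. As an application, we show that outside a closed set of zero length, the crack of a minimizer is $C^{1,1}$ and the contact pressure is Lipschitz.
\end{abstract}

\tableofcontents

\section{Introduction}

In the model of brittle fracture of {\sc Francfort} and {\sc Marigo} \cite{FM}, a planar elastic body $\Omega$ at equilibrium minimizes the Griffith functional
$$G(u,\Omega):=\int_\Omega \C e(u):e(u)\,dx+\HH^1(J_u\cap\Omega).$$
Here $u:\Omega\to\R^2$ is the displacement, $e(u)$ is its symmetrized gradient, $\C$ is an elasticity tensor, and the jump set $J_u$ represents the crack.

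A good deal is now known about minimizers. Their crack is essentially closed \cite{CFI,CCI} and uniformly rectifiable \cite{Lab}. {\sc Labourie} and {\sc Lemenant} \cite{LL} proved the uniform concentration property and deduced that minimality passes to Hausdorff limits. Epsilon-regularity theorems were first obtained under topological assumptions \cite{BIL,LL1}. {\sc Friedrich}, {\sc Labourie} and {\sc Stinson} \cite{FLS,FLS2} removed these assumptions in the plane, where the crack is $C^{1,1/2}$ outside a set of dimension less than one. Connected cracks in isotropic media are described in \cite{LLN}.

All these works concern a model in which the two lips of the crack may pass through each other. Indeed $G$ is even in $u$, so the body breaks under compression exactly as it does under traction. The standard remedy is to impose the non-interpenetration constraint
\begin{equation}\label{eq_ni}
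[u]\cdot\nu_u\ge0\quad\text{on }J_u,
\end{equation}
where $\nu_u$ is the normal to the crack and $[u]$ is the jump. The constrained functional has been studied from the point of view of approximation and linearization \cite{CCF,CSS,ADF}, but to our knowledge nothing is known about the smoothness of its cracks.

The constraint is not a perturbation of the existing theory. That theory relies on competitors obtained by cutting out a ball, by adding a small wall of crack along a sphere, or by deforming the crack. In general, each of these operations violates \eqref{eq_ni}. Even the elementary bound $\int_{B(x,r)}|e(u)|^2\le Cr$, with $C$ depending only on $\C$, is false. Moreover, the constraint can be active along the whole crack, whose lips then slide on each other under pressure (see Proposition \ref{prop_example} for both facts). Along such a crack the tangent is tied to the direction of the jump, so the crack and the displacement cannot be modified separately.

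The purpose of this paper is to prove partial regularity for the constrained model. We first state the result for minimizers; precise definitions are given in Section \ref{sec_def}.

\begin{theorem}[Partial regularity of minimizers]\label{thm_min}
Let $u$ be a minimizer of the Griffith functional under the non-interpenetration constraint in an open set $\Omega\subset\R^2$, with or without a fidelity term, and let $K$ be its crack. There is a relatively closed set $\Sigma\subset K$ with $\HH^1(\Sigma)=0$ such that, near each point of $K\setminus\Sigma$,
\begin{enumerate}[label=(\roman*)]
\item $K$ is a $C^{1,1}$ curve;
\item $u$ is $C^{1,\beta}$ up to $K$ on each side, for every $\beta<1$, and $[u]\ne0$;
\item there is a Lipschitz function $\lambda\ge0$ on $K$ such that $\C e(u)\nu=-\lambda\nu$ on both sides of $K$ and $\lambda\,[u]\cdot\nu=0$.
\end{enumerate}
\end{theorem}

The function $\lambda$ is the contact pressure. For contact along a prescribed surface, the natural threshold is $u\in C^{1,1/2}$, with a pressure that vanishes like a square root at the edge of the contact zone (see \cite{And} for the Signorini problem). Theorem \ref{thm_min} shows that this singularity disappears when the crack is free to choose its shape. The theorem is deduced from our main result, Theorem \ref{thm_main}, which is an epsilon-regularity theorem for almost-minimizers.

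Here is an outline of the proof of Theorem \ref{thm_main}. We work in a disc where the elastic energy is small, the jump is large, and most of the crack lies on a flat Lipschitz graph. As in the planar Mumford-Shah theory \cite{Bonnet,David}, we select a circle which the crack crosses at two points $p$ and $q$. The Korn inequality of \cite{CCS} lets us do this in such a way that $u$ is a Sobolev function on each of the two arcs (Lemma \ref{lem_circle}). No wall is then needed.

We next extend the two boundary values to fields $v^+$ and $v^-$ on the disc. The usual competitor would jump from $v^-$ to $v^+$ across the chord $[p,q]$, but this violates \eqref{eq_ni} where the lips slide. We use instead a curve from $p$ to $q$ along which the normal component of $v^+-v^-$ has a constant sign. Since the jump is large, such a curve can be found very close to the chord. The sign is decided by the divergence theorem. In this way the pointwise constraint is reduced, up to a negligible error, to \emph{one scalar inequality} on the net opening of the crack (Proposition \ref{prop_comparison}). This is the main new idea. The multiplier of this inequality is a constant pressure, which does not affect the decay of the elastic energy.

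It remains to bound the length of the crack from below and to improve its flatness. A slicing argument, adapted from \cite[Lemma 4.4]{LL}, shows that most lines which cross the chord meet the crack. Hence the crack has nearly maximal Favard length, and a theorem of {\sc Chang}, {\sc D\k{a}browski}, {\sc Orponen} and {\sc Villa} \cite{CDOV} provides a better Lipschitz graph. The idea of using a large jump as an initial condition comes from \cite{David,FLS}. Unlike \cite{FLS}, we use neither Ahlfors-regularity nor the piecewise Korn inequality. Along the way we need the essential closedness of the crack. This follows the scheme of \cite{DCL,CFI}, in which the competitors have no crack, and we claim no novelty for it.

Our results have two limitations. They are two-dimensional, and they say nothing about the structure of the set $\Sigma$. In particular, we do not address the elastic analogue of the Mumford-Shah conjecture, whose scalar version was settled recently \cite{Dea}.

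\section{Definitions and statement of the main result}\label{sec_def}

Throughout, $\Omega$ is an open subset of $\R^2$ and $B_r:=B(0,r)$. A rigid motion is an affine map with skew-symmetric gradient. An \emph{$\eps$-Lipschitz graph with normal $n$} is a set $\{x_2=f(x_1)\}$, where $f:\R\to\R$ is $\eps$-Lipschitz and the coordinates are taken in an orthonormal basis whose second vector is $n$. Unless otherwise stated, $C\ge1$ denotes a constant which depends only on $\C$.

\heading{Elasticity tensor.}
We fix a symmetric linear map $\C$ on $\R^{2\times2}$ which vanishes on skew-symmetric matrices and is positive definite on symmetric ones. We write $W(\xi):=\C\xi:\xi$, and we denote by $S$ the symmetric matrix such that $\C S=I$.

\heading{Admissible displacements.}
We refer to \cite{DM} for the space $GSBD$. As usual, $GSBD^2$ consists of those $u$ for which $e(u)\in L^2$ and $\HH^1(J_u)<+\infty$. We say that $u$ is \emph{admissible} if $u\in GSBD^2_{\rm loc}(\Omega)\cap L^2_{\rm loc}(\Omega;\R^2)$ and
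\begin{equation}\label{eq_adm}
\mu_u:=\Div u-\tr e(u)\,dx\ \ge0\quad\text{in the sense of distributions.}
\end{equation}
Then $\mu_u$ is a Radon measure, which records the opening of the crack. If $u\in SBD^2_{\rm loc}(\Omega)$, then $u\in L^2_{\rm loc}$ and $\mu_u=[u]\cdot\nu_u\,\HH^1\mres J_u$, so \eqref{eq_adm} is exactly \eqref{eq_ni}. The \emph{crack} of $u$, denoted by $K$, is the support in $\Omega$ of the measure $\HH^1\mres J_u$.

\heading{Minimizers and almost-minimizers.}
A \emph{competitor} of $u$ in a disc $B\subset\subset\Omega$ is an admissible $v$ which coincides with $u$ outside a compact subset of $B$.

\begin{definition}\label{def_min}
Let $u$ be admissible.
\begin{enumerate}[label=(\roman*)]
\item Given $\kappa\ge0$ and $g\in L^\infty(\Omega;\R^2)$, we say that $u$ is a \emph{minimizer} if, for every disc $B\subset\subset\Omega$ and every competitor $v$ in $B$,
$$G(u,B)+\kappa\int_B|u-g|^2\,dx\le G(v,B)+\kappa\int_B|v-g|^2\,dx.$$
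\item Given $\Lambda\ge0$ and $\alpha\in(0,1)$, we say that $u$ is an \emph{almost-minimizer} if, for every disc $B\subset\subset\Omega$ of radius $r\le1$ and every competitor $v$ in $B$,
$$G(u,B)\le G(v,B)+\Lambda r^{1+\alpha}+\Lambda\int_B|v|^2\,dx.$$
\end{enumerate}
\end{definition}

A minimizer is an almost-minimizer for every $\alpha$, with $\Lambda=2\kappa(1+\pi\|g\|_\infty^2)$. Existence is checked in Proposition \ref{prop_existence}. All our competitors belong to $SBD^2_{\rm loc}$ whenever $u$ does. Our results therefore also apply to minimizers in $SBD^2$ under the pointwise constraint \eqref{eq_ni}.

\heading{Normalized elastic energy.}
For $B(x,r)\subset\subset\Omega$, we set
$$\omega(x,r):=\frac1r\int_{B(x,r)}|e(u)|^2\,dy.$$

\heading{Sound discs and split discs.}
Smallness will be measured by a single parameter $t\in(0,1)$, to which we always associate
$$\eps:=t^{1/100}\qquad\text{and}\qquad\delta:=t^4.$$

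\begin{definition}\label{def_discs}
Let $u$ be an almost-minimizer, and let $B(x,r)\subset\subset\Omega$ be such that $r\le1$ and $\omega(x,r)\le t$.

The disc is \emph{$t$-sound} if $\HH^1(J_u\cap B(x,r))\le\eps r$ and there is $M\ge0$ such that $|u|\le M$ on at least half of $B(x,r/4)$ and
\begin{equation}\label{eq_gauge}
\Lambda(r^\alpha+rM^2)\le\delta.
\end{equation}

The disc is \emph{$t$-split} if there are an $\eps$-Lipschitz graph $\Gamma$ with normal $n$ and two vectors $b^\pm\in\R^2$ such that, with $b:=b^+-b^-$,
\begin{enumerate}[label=(\alph*)]
\item $\dist(x,\Gamma)\le r/20$ and $\HH^1((J_u\setminus\Gamma)\cap B(x,r))\le\eps r$;
\item $|u-b^\pm|\le\delta|b|$ on at least half of the disc $D^\pm:=B(x\pm rn/3,\,r/10)$;
\item $\sqrt r\le\delta|b|$, and \eqref{eq_gauge} holds with $M:=|b^+|+|b^-|$.
\end{enumerate}
\end{definition}

The direction of $b$ is arbitrary, so open cracks and sliding cracks are treated together.

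\begin{remark}[Rescaling]\label{rmk_scaling}
Given a sound or split disc $B(x,r)$, we shall replace $u$ by $r^{-1/2}u(x+r\,\cdot)$, and $b^\pm$, $M$ by $r^{-1/2}b^\pm$, $r^{-1/2}M$. We then simply say that $B_1$ is sound or split. In the split case we have $\delta|b|\ge1$. In both cases, if $\rho<1$ and $v$ is admissible, with $v=u$ outside $B_\rho$ and $|v|\le C(1+M)$ in $B_\rho$, then
\begin{equation}\label{eq_almost}
G(u,\overline B_\rho)\le G(v,\overline B_\rho)+C\delta.
\end{equation}
This follows from \eqref{eq_gauge} and from Definition \ref{def_min} applied in $B_{\rho'}$, with $\rho'\downarrow\rho$.
\end{remark}

We can now state the main result.

\begin{theorem}\label{thm_main}
For each $\alpha\in(0,1)$, there are $t_1>0$ and $C_0\ge1$ (depending on $\C$, $\alpha$) with the following property. Set $\gamma:=\alpha/1200$ and let $u$ be an almost-minimizer in $\Omega$. If $x\in K$ and $B(x,r)$ is $t_1$-split, then $K$ is a $C^{1,\gamma}$ curve in a neighborhood of $x$, and
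\begin{equation}\label{eq_morrey}
\omega(y,s)\le C_0(s/r)^{2\gamma}\quad\text{for all }y\in K\cap B(x,r/10)\text{ and }0<s\le r/2.
\end{equation}
Moreover $u\in H^1_{\rm loc}(\Omega\setminus K)$, $\HH^1(K\setminus J_u)=0$, and $\HH^1$-almost every point of $K$ is the center of a $t_1$-split disc. In particular, $K$ is locally a $C^{1,\gamma}$ curve outside a relatively closed set of zero length.
\end{theorem}

\section{Preliminaries}

\subsection{Standard properties}

Let $u\in GSBD^2_{\rm loc}(\Omega)$. The set $J_u$ is rectifiable, and $u$ has distinct one-sided approximate limits at its points. For each unit vector $\xi$ and almost every line with direction $\xi$, the restriction of $u\cdot\xi$ to the line is in $SBV_{\rm loc}$. Its approximate derivative is $e(u)\xi\cdot\xi$, and its jump points belong to $J_u$. Two $GSBD$ functions have the same symmetrized gradient almost everywhere on the set where they coincide. For all this, see \cite[Sections 6, 8 and 9]{DM}.

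We use two further theorems. In the first, $P(Z)$ is the perimeter of $Z$ in $\R^2$.

\begin{theorem}[{\cite[Theorem 4.1]{CCS}}]\label{thm_ccs}
Let $T$ be an open square and $v\in GSBD^2(T)$. There are a set $Z\subset T$ and a function $\tilde v\in H^1(T;\R^2)$ such that $\tilde v=v$ almost everywhere in $T\setminus Z$ and
$$P(Z)\le C\HH^1(J_v),\qquad\int_T|e(\tilde v)|^2\le C\int_T|e(v)|^2,$$
where $C$ is universal. In particular $|Z|\le C\HH^1(J_v)^2$.
\end{theorem}

The \emph{Favard length} of a Borel set $A\subset\R^2$ is $\Fav(A):=\int_0^\pi\HH^1(\pi_\vartheta(A))\,d\vartheta$, where $\pi_\vartheta$ is the orthogonal projection onto the line of angle $\vartheta$. If $A$ is rectifiable, then $\Fav(A)\le2\HH^1(A)$, with equality for segments.

\begin{theorem}[{\cite[Theorem 1.1]{CDOV}}]\label{thm_favard}
Let $A\subset B_1$ be a Borel set of finite length such that $2\HH^1(A)-\Fav(A)\le\eta$, where $\eta>0$. Then there is a $C\eta^{1/70}$-Lipschitz graph $\Gamma$ such that $\HH^1(A\setminus\Gamma)\le C\eta^{1/70}$, where $C$ is universal.
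\end{theorem}

Finally, we shall use the following classical facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F_affine} If $a$ is affine and $A\subset B_1$ satisfies $|A|\ge c>0$, then $\|a\|_{L^\infty(B_1)}\le C(c)\|a\|_{L^2(A)}$; see \cite[Lemma A.1]{LL}.
\item\label{F_korn} The Korn-Poincar\'e inequality holds with a uniform constant on domains which are uniformly bilipschitz images of a square; see \cite{ADM}.
\item\label{F_harm} The harmonic extension $H$ is bounded from $H^1(\partial B_1)$ to $H^{3/2}(B_1)\subset W^{1,4}(B_1)$, and compact from $H^1(\partial B_1)$ to $H^1(B_1)$.
\item\label{F_ell} Let $v\in H^1$ be a weak solution of $\dv\C e(v)=F$ on one side of a $C^{1,\beta}$ curve, where $0<\beta<1$. If $F$ is bounded and the traction $\C e(v)\nu$ is $C^{0,\beta}$, then $v$ is $C^{1,\beta}$ up to the curve. If the curve is a line and both data vanish, then $|e(v)|$ is locally bounded, up to the line, by a constant times $\|e(v)\|_{L^2}$. See \cite{ADN,GM}.
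\end{enumerate}

\subsection{Gluing along a circle}

\begin{lemma}\label{lem_generic}
Let $u$ be an admissible Borel function in a neighborhood of $\overline B_1$. For almost every $\rho\in(0,1)$, the disc $B=B_\rho$, with outer normal $n_B$, has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\HH^1(J_u\cap\partial B)=0$ and $\int_{\partial B}u\cdot n_B\,d\HH^1\ge\int_B\tr e(u)\,dx$.
\item Consider the lines which meet $B$ and miss $J_u\cap B$. For almost every such line, with direction $\xi$ and meeting $\partial B$ at $z$ and $z'$,
$$|(u(z')-u(z))\cdot\xi|\le\int_{[z,z']}|e(u)|\,d\HH^1.$$
\item Let $v$ be equal to $u$ outside $B$ and, in $B$, to an $SBD^2$ function with trace $u$ on $\partial B$. Then $\HH^1(J_v\cap\partial B)=0$, and $v$ is admissible provided that $[v]\cdot\nu_v\ge0$ on $J_v\cap B$.
\end{enumerate}
\end{lemma}

We call such a radius \emph{generic}.

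\begin{proof}
For almost every $\rho$, the measures $\mu_u$ and $\HH^1\mres J_u$ do not charge $\partial B$, and $\HH^1$-almost every point of $\partial B$ is a Lebesgue point of $u$. We may also require that $\rho$ is a Lebesgue point of the map $s\mapsto u(s\,\cdot)\in L^1(\partial B_1)$. Approximating $\mathbf 1_B$ by radial cut-off functions, we then get
\begin{equation}\label{eq_divB}
\Div(u\mathbf 1_B)=(\Div u)\mres B-(u\cdot n_B)\,\HH^1\mres\partial B.
\end{equation}
The left-hand side has total mass zero and $\mu_u\ge0$, whence (i).

In (iii), the function $v=u\mathbf 1_{B^c}+v\mathbf 1_B$ is a sum of two $GSBD^2_{\rm loc}$ functions. Its two one-sided limits agree at almost every point of $\partial B$. By \eqref{eq_divB}, the boundary terms in $\Div v$ cancel. Thus $\mu_v=\mu_u\mres B^c+[v]\cdot\nu_v\,\HH^1\mres(J_v\cap B)$.

For (ii), consider the pairs $(z,\xi)$ such that $s\mapsto u(z+s\xi)\cdot\xi$ is not approximately continuous at $s=0$. By Fubini's theorem they form a null set of $B_1\times\partial B_1$, and hence a null set of $\partial B_\rho\times\partial B_1$ for almost every $\rho$. The claim then follows by slicing.
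\end{proof}

\section{Comparison with a single curve}\label{sec_comparison}

The goal of this section is Proposition \ref{prop_comparison}, which is the only place in the proof of Theorem \ref{thm_main} where minimality is used. Throughout the section, $B_1$ is $t$-sound or $t$-split in the sense of Remark \ref{rmk_scaling}, and $t$ is small enough depending on $\C$.

In the split case, we use coordinates in which $\Gamma=\{x_2=f(x_1)\}$, so that $|f|\le1/16$ on $[-1,1]$. We set
$$Q:=(-1/2,1/2)^2,\qquad Q^\pm:=\{x\in Q:\pm(x_2-f(x_1))>0\}.$$
In the sound case, we set $Q^+=Q^-:=Q$.

\subsection{Choice of a good circle}

\begin{lemma}\label{lem_circle}
There are functions $U^\pm\in H^1(Q;\R^2)$, rigid motions $a^\pm$ and a generic radius $\rho\in(1/3,1/2)$ such that, with $B:=B_\rho$,
\begin{gather}
|Q^\pm\cap\{u\ne U^\pm\}|\le C\eps,\qquad u=U^\pm\ \ \HH^1\text{-a.e. on }\partial B\cap Q^\pm,\label{eq_U1}\\
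\|U^\pm-a^\pm\|_{H^1(Q)}+\|U^\pm-a^\pm\|_{H^1(\partial B)}\le C\sqrt t.\label{eq_U2}
\end{gather}
In the split case,
\begin{equation}\label{eq_U3}
|a^\pm-b^\pm|\le C\delta|b|\quad\text{in }B_1.
\end{equation}
In the sound case, $U^+=U^-$ and $a^+=a^-$. In both cases, $|a^\pm|\le C(1+M)$ in $B_1$.
\end{lemma}

\begin{proof}
We begin with the split case.

\step{Step 1. Two Lipschitz domains.}
Let $\eta>0$ be a small universal constant, to be fixed in Step 2. Let $X$ be the closed set of those $x_1\in\R$ such that
$$\HH^1\big((J_u\setminus\Gamma)\cap B_1\cap\{y:|y_1-x_1|<s\}\big)\le\eta s\quad\text{for all }s>0.$$
The maximal inequality gives $|\R\setminus X|\le C\eps$. We set $\psi:=\dist(\cdot,X)\le C\eps$ and
$$O^\pm:=\{x\in Q:\pm(x_2-f(x_1))>\psi(x_1)\}.$$
These domains are uniformly bilipschitz images of a square. The set $Q^\pm\setminus O^\pm$ is contained in
$$\Theta:=\{x:\ x_1\notin X,\ |x_2-f(x_1)|\le\psi(x_1)\}.$$
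By considering the components of $\R\setminus X$, we see that $\Theta$ is covered by sets whose diameters add up to at most $C\eps$.

\step{Step 2. Sobolev replacement.}
Take a Whitney decomposition of $B_1\cap\{x_2>f(x_1)\}$ into squares $T$ of side $\ell_T$, such that the doubles $2T$ stay in this set and have bounded overlap. Let $(\phi_T)$ be a partition of unity with $\phi_T$ supported in $\frac32T$ and $|\nabla\phi_T|\le C/\ell_T$. We keep only the squares for which $\frac32T$ contains a point $z$ of $O^+$. For such a square,
$$\ell_T\ge C^{-1}(z_2-f(z_1))\ge C^{-1}\psi(z_1).$$
The projection of $2T$ on the first axis thus lies within distance $C\ell_T$ of a point of $X$. It follows that $\HH^1(J_u\cap2T)\le C\eta\ell_T$.

Let $u_T$ and $Z_T$ be given by Theorem \ref{thm_ccs} in $2T$, so that $|Z_T|\le C\eta^2\ell_T^2$. If the supports of $\phi_T$ and $\phi_{T'}$ meet, then $2T\cap2T'$ is a rectangle with sides comparable to $\ell_T$. We fix $\eta$ so small that $u_T-u_{T'}$ vanishes on at least half of this rectangle. By \ref{F_affine} and \ref{F_korn},
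$$\|u_T-u_{T'}\|_{L^2(2T\cap2T')}\le C\ell_T\|e(u)\|_{L^2(2T\cup2T')}.$$
Define $U^+:=\sum_T\phi_Tu_T$ in $O^+$. Since $\sum_T\nabla\phi_T=0$ in $O^+$, the last estimate gives $\int_{O^+}|e(U^+)|^2\le Ct$. By \ref{F_korn}, there is a rigid motion $a^+$ with $\|U^+-a^+\|_{H^1(O^+)}\le C\sqrt t$. We extend $U^+-a^+$ to $Q$, multiplying its $H^1$ norm by at most $C$.

We construct $U^-$ and $a^-$ in the same way, and we let $Z$ be the union of all the sets $Z_T$ from both sides. Then $u=U^\pm$ almost everywhere in $O^\pm\setminus Z$. Also $P(Z)\le C\eps$, and so $|Z|\le C\eps^2$. This proves the first part of \eqref{eq_U1}.

\step{Step 3. Choice of the radius.}
The radii for which $\partial B_\rho$ meets $\Theta$ form a set of measure at most $C\eps$. By the coarea formula, $\mathbf 1_Z$ is essentially constant on $\partial B_\rho$, except for a set of radii of measure at most $P(Z)$. This constant equals $1$ only for a set of radii in $(1/3,1/2)$ of measure at most $C|Z|$. Almost all the remaining radii are generic and satisfy the second part of \eqref{eq_U1}. Chebyshev's inequality lets us choose one of them for which \eqref{eq_U2} holds.

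\step{Step 4. The rigid motions.}
By \eqref{eq_U1} and \eqref{eq_U2}, for every $s>0$,
\begin{equation}\label{eq_cheb}
|Q^\pm\cap\{|u-a^\pm|>s\}|\le C\eps+Ct/s^2.
\end{equation}
Since $D^\pm\subset Q^\pm$, we get $|a^\pm-b^\pm|\le1+\delta|b|\le2\delta|b|$ on at least a quarter of $D^\pm$. Then \eqref{eq_U3} follows from \ref{F_affine}, and it implies $|a^\pm|\le CM$.

In the sound case, we apply Theorem \ref{thm_ccs} and \ref{F_korn} directly in $Q$. We then argue as in Steps 3 and 4, with $B_{1/4}$ in place of $D^\pm$.
\end{proof}

\subsection{Size of holes through projections}

In the split case, $\partial B$ meets $\Gamma$ at exactly two points $p$ and $q$. The chord $[p,q]$ passes within distance $1/16$ of the origin, so $|p-q|\ge3/5$. It cuts $B$ into two parts $B^\pm$, where $B^\pm$ is adjacent to the arc $\partial B\cap Q^\pm$.

\begin{lemma}\label{lem_holes}
In the split case,
\begin{equation}\label{eq_holes}
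2\HH^1(J_u\cap B)\ge\Fav(J_u\cap B)\ge2|p-q|-Ct^2,
\end{equation}
and
\begin{equation}\label{eq_bilateral}
\HH^1(\Gamma\cap B\setminus J_u)\le C\eps.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq_U1}, \eqref{eq_U2}, \eqref{eq_U3} and the Sobolev embedding on the circle, we have $|u-b^\pm|\le C\delta|b|$ almost everywhere on $\partial B\cap Q^\pm$.

Consider a direction $\xi$ such that $|b\cdot\xi|\ge\sqrt\delta\,|b|$. The other directions form a set of measure at most $C\sqrt\delta$. A line with direction $\xi$ which crosses the chord meets both arcs. If it misses $J_u\cap B$, then Lemma \ref{lem_generic}(ii) shows, up to a null set of lines, that the integral of $|e(u)|$ over its intersection with $B$ is at least
$$\sqrt\delta\,|b|-C\delta|b|\ge\tfrac12\sqrt\delta\,|b|\ge\tfrac12\delta^{-1/2}.$$
As $\int_B|e(u)|\le C$, these lines project onto a subset of $\xi^\perp$ of measure at most $C\sqrt\delta$. Integrating in $\xi$ and recalling that $\sqrt\delta=t^2$, we obtain \eqref{eq_holes}.

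It follows that $\HH^1(J_u\cap\Gamma\cap B)\ge|p-q|-C\eps$. Since $\HH^1(\Gamma\cap B)\le(1+\eps)|p-q|$, this gives \eqref{eq_bilateral}.
\end{proof}

\subsection{Construction of the competitor}

In the split case, given a pair $w=(w^+,w^-)$ of functions in $H^1(B;\R^2)$, we write
$$E(w):=e(w^+)\mathbf 1_{B^+}+e(w^-)\mathbf 1_{B^-}.$$
We also fix $\phi\in C_c^\infty(B;\R^2)$ such that
\begin{equation}\label{eq_phi}
\|\phi\|_{C^1}\le C\quad\text{and}\quad\int_{B^+}\dv\phi\,dx=-1.
\end{equation}
For instance, $\phi$ can be a multiple of $\phi_0n$, where $\phi_0\ge0$ is a fixed cut-off function supported in $B_{1/4}$ and equal to $1$ in $B_{1/8}$.

\begin{proposition}\label{prop_comparison}
Assume that $B_1$ is $t$-split. Let $w^\pm\in W^{1,4}(B;\R^2)$ have norm at most $1$ and trace $U^\pm-a^\pm$ on $\partial B$. If
\begin{equation}\label{eq_flux}
\int_B\tr E(w)\,dx\le\int_B\tr e(u)\,dx,
\end{equation}
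then
\begin{equation}\label{eq_comparison}
G(u,B)\le\int_BW(E(w))\,dx+|p-q|+Ct^2.
\end{equation}
If $B_1$ is $t$-sound, the same holds with $w^+=w^-$ and $E(w):=e(w^+)$, without the condition \eqref{eq_flux} and without the term $|p-q|$.
\end{proposition}

\begin{proof}
In the sound case, we set $v:=a^++w^+$ in $B$ and $v:=u$ elsewhere. This function is admissible by Lemma \ref{lem_generic}(iii), and \eqref{eq_almost} gives the claim. We turn to the split case.

\step{Step 1. The new crack.}
We set
$$v^+:=a^++w^++\sqrt\delta\,\phi,\qquad v^-:=a^-+w^-,\qquad d:=v^+-v^-.$$
These functions are continuous on $\overline B$. By \eqref{eq_U3} and the inequality $\delta|b|\ge1$, we have $|d-b|\le C\delta|b|$ on $\overline B$.

Take orthonormal coordinates in which the chord is $[0,l]\times\{0\}$ and $B^+$ lies above it. The rhombus $\Delta$ of Lemma \ref{lem_curve} has its vertices in $\overline B$, two of them in $B$, so it lies in $B\cup\{p,q\}$. That lemma provides a $C^1$ graph $L$ from $p$ to $q$, with slope at most $C\delta$ over the chord, such that
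\begin{equation}\label{eq_sign}
\text{either }d\cdot\nu\ge0\text{ everywhere on }L,\quad\text{or }d\cdot\nu<0\text{ everywhere on }L.
\end{equation}
Here $\nu$ is the upward unit normal to $L$. The curve $L$ cuts $B$ into two Lipschitz domains $B_L^\pm$, and $|B_L^\pm\triangle B^\pm|\le C\delta$. We define $v:=v^\pm$ in $B_L^\pm$ and $v:=u$ outside $B$. By \eqref{eq_U1}, the inner trace of $v$ on $\partial B$ is $u$.

\step{Step 2. The constraint.}
The gradients of $w^\pm$ are bounded in $L^4$. By H\"older's inequality, \eqref{eq_phi} and \eqref{eq_flux},
$$\int_B\tr e(v)\le\int_B\tr E(w)-\sqrt\delta+C\delta^{3/4}\le\int_B\tr e(u).$$
The divergence theorem in $B_L^+$ and in $B_L^-$, together with Lemma \ref{lem_generic}(i), gives
$$\int_Ld\cdot\nu\,d\HH^1=\int_{\partial B}u\cdot n_B\,d\HH^1-\int_B\tr e(v)\,dx\ \ge0.$$
This excludes the second alternative in \eqref{eq_sign}. Hence $v$ is admissible, by Lemma \ref{lem_generic}(iii).

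\step{Step 3. Energy comparison.}
We have $\HH^1(L)\le|p-q|+C\delta$ and, by H\"older's inequality again,
$$\int_BW(e(v))\le\int_BW(E(w))+C\sqrt\delta.$$
Since $|v|\le C(1+M)$ in $B$ and $\HH^1(J_v\cap\partial B)=0$, the conclusion follows from \eqref{eq_almost}.
\end{proof}

\begin{corollary}\label{cor_comparison}
For every $w$ as in Proposition \ref{prop_comparison},
\begin{equation}\label{eq_energy}
\int_BW(e(u))\,dx\le\int_BW(E(w))\,dx+Ct^2.
\end{equation}
Moreover, in the sound case $\HH^1(J_u\cap B)\le Ct$. In the split case there is a $Ct^{1/70}$-Lipschitz graph $\Gamma'$ such that
\begin{equation}\label{eq_newgraph}
\HH^1(J_u\cap B\setminus\Gamma')\le Ct^{1/70}.
\end{equation}
\end{corollary}

\begin{proof}
Inequality \eqref{eq_energy} follows from \eqref{eq_comparison} and, in the split case, from \eqref{eq_holes}.

Now let $w^\pm$ be the harmonic extension of the trace of $U^\pm-a^\pm$. By \eqref{eq_U2} and \ref{F_harm}, its $W^{1,4}$ norm is at most $C\sqrt t$. In the split case, we add $C\sqrt t\,\phi$ to $w^+$, with $C$ large enough for \eqref{eq_flux} to hold. Proposition \ref{prop_comparison} then gives $\HH^1(J_u\cap B)\le Ct$ in the sound case, and $\HH^1(J_u\cap B)\le|p-q|+Ct$ in the split case. In the latter case, \eqref{eq_holes} yields
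$$2\HH^1(J_u\cap B)-\Fav(J_u\cap B)\le Ct,$$
and we apply Theorem \ref{thm_favard}.
\end{proof}

\section{Decay estimates and proof of the main result}

\subsection{Decay of the elastic energy}

\begin{lemma}\label{lem_decay}
There is $C_1\ge1$ (depending on $\C$) such that the following holds for each $\theta\in(0,1/100)$. If $B_1$ is $t$-sound or $t$-split and $t$ is small enough (depending on $\C$, $\theta$), then
$$\omega(y,\theta)\le C_1\theta t\quad\text{for all }y\in B_{1/10}.$$
\end{lemma}

\begin{proof}
We treat the split case. The sound case is the same, with no chord, no condition on the trace of $E(w)$, and $\lambda=0$.

\step{Step 1. Contradiction and compactness.}
Suppose that the estimate fails for a sequence $(u_k,t_k,y_k)$ with $t_k\to0$. We apply Lemma \ref{lem_circle} to each $u_k$, and we define on $B_1$
$$V_k^\pm(z):=t_k^{-1/2}(U_k^\pm-a_k^\pm)(\rho_kz),\qquad e_k(z):=t_k^{-1/2}\rho_k\,e(u_k)(\rho_kz).$$
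We pass to a subsequence along which $V_k^\pm\rightharpoonup V^\pm$ weakly in $H^1(B_1)$, and the traces converge weakly in $H^1(\partial B_1)$. We can also assume that the rescaled chords, and hence the rescaled graphs, converge to a chord of $B_1$. This chord is at distance at most $3/16$ from the origin and cuts $B_1$ into two parts $B_1^\pm$. In the rest of the proof, $E(\cdot)$ and $\phi$ refer to this limit chord.

The sequence $(e_k)$ is bounded in $L^2(B_1)$ by a universal constant. By \eqref{eq_U1}, $e_k=e(V_k^\pm)$ in $B_1^\pm$ outside a set whose measure tends to $0$. Therefore $e_k\rightharpoonup E(V)$ weakly in $L^2(B_1)$.

\step{Step 2. Minimality of the limit.}
We claim that
\begin{equation}\label{eq_limsup}
\limsup_{k\to+\infty}\int_{B_1}W(e_k)\le\int_{B_1}W(E(w))
\end{equation}
whenever $w^\pm\in V^\pm+H^1_0(B_1;\R^2)$ and $\int_{B_1}\tr E(w)\le\int_{B_1}\tr E(V)$.

By \ref{F_harm}, functions of class $W^{1,4}$ are dense in $V^\pm+H_0^1$. After adding a small multiple of $\phi$ to $w^+$, we may therefore assume that $w^\pm\in W^{1,4}$ and that the inequality between the two integrals is strict. Set $w_k^\pm:=w^\pm+H(V_k^\pm-V^\pm)$. By \ref{F_harm}, this sequence is bounded in $W^{1,4}$ and converges to $w^\pm$ in $H^1$. For large $k$, the functions $\sqrt{t_k}\,w_k^\pm(\cdot/\rho_k)$ thus satisfy all the assumptions of Proposition \ref{prop_comparison}, including \eqref{eq_flux}. Dividing \eqref{eq_energy} by $t_k$ and letting $k\to+\infty$, we get \eqref{eq_limsup}.

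\step{Step 3. Conclusion.}
The choice $w=V$ in \eqref{eq_limsup} shows that $e_k\to E(V)$ strongly in $L^2$. Then \eqref{eq_limsup} says that $V$ minimizes $\int W(E(\cdot))$ under one linear constraint. Hence there is $\lambda\in\R$ such that
$$\int_{B_1}\big(\C E(V)+\lambda I\big):E(\varphi)\,dx=0\quad\text{for all }\varphi^\pm\in H_0^1(B_1;\R^2).$$
Testing with $\varphi=(\phi,0)$ gives $|\lambda|\le C$. Since $\C S=I$, the function $V^\pm(z)+\lambda Sz$ solves the homogeneous system in $B_1^\pm$, with zero traction on the chord. By \ref{F_ell}, $|E(V)|\le C$ in $B_{1/2}$. As $\rho_k^{-1}B(y_k,\theta)\subset B_{1/2}$, strong convergence yields
$$\limsup_{k\to+\infty}\frac1{t_k}\int_{B(y_k,\theta)}|e(u_k)|^2\le C\theta^2.$$
This is a contradiction if $C_1>C$.
\end{proof}

\subsection{Passing to a smaller disc}

\begin{proposition}\label{prop_iteration}
There are $\theta\in(0,1/100)$ and $0<t_1\le t_0<1$ (depending on $\C$, $\alpha$) such that the following holds with $\tau:=\theta^{\alpha/12}$. Let $y\in B(x,r/10)$.
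\begin{enumerate}[label=(\roman*)]
\item If $B(x,r)$ is $t$-sound with $t\le t_0$, then $B(y,\theta r)$ is $\tau t$-sound.
\item If $B(x,r)$ is $t$-split with $t\le t_1$, then either $B(y,\theta r)$ is $\tau t$-split, or $B(y,\theta r/20)$ is $t_0$-sound.
\end{enumerate}
\end{proposition}

\begin{proof}
We rescale as in Remark \ref{rmk_scaling} and use the notation of Section \ref{sec_comparison}. The constants $C$ below do not depend on $\theta$. We first choose $\theta$, then $t_0$, and finally $t_1$. The parameters associated with $\tau t$ are
$$\eps':=(\tau t)^{1/100}\qquad\text{and}\qquad\delta':=\theta^{\alpha/3}\delta.$$
We take $\theta$ so small that $C_1\theta\le\tau$. By Lemma \ref{lem_decay}, we then have $\omega(y,\theta)\le\tau t$ in both cases.

\step{Step 1. The condition \eqref{eq_gauge}.}
In each case below, the new constant $M'$ is at most $C(1+M)$ in the rescaled variables. In the original variables this reads $M'\le C(\sqrt r+M)$. For $r'\le\theta r$ and small $\theta$, we obtain
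$$\Lambda(r'^\alpha+r'M'^2)\le C\theta^\alpha\Lambda(r^\alpha+rM^2)\le\delta'.$$
By \eqref{eq_cheb} with $s=1$, we have $|u|\le C(1+M)$ in $Q$ outside a set of measure at most $C\eps$. This provides the constant $M'$ for the sound discs in (i) and (ii).

\step{Step 2. Sound discs.}
By Corollary \ref{cor_comparison}, $\HH^1(J_u\cap B(y,\theta))\le Ct$. This is at most $\eps'\theta$ if $t_0$ is small, and (i) follows.

\step{Step 3. Split discs.}
Let $\Gamma'$ be the graph of Corollary \ref{cor_comparison}, and let $n'$ be its normal, oriented so that $n'\cdot n\ge0$.

Suppose first that $\dist(y,\Gamma')>\theta/20$. Then $\HH^1(J_u\cap B(y,\theta/20))\le Ct^{1/70}$ and $\omega(y,\theta/20)\le20t/\theta$. Together with Step 1, this shows that $B(y,\theta/20)$ is $t_0$-sound if $t_1$ is small.

Suppose now that $\dist(y,\Gamma')\le\theta/20$. For small $t_1$ we have $Ct^{1/70}\le\eps'\theta$, so $\Gamma'$ is $\eps'$-Lipschitz and satisfies (a) in $B(y,\theta)$.

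By \eqref{eq_holes} and \eqref{eq_newgraph}, the set $\Gamma\cap\Gamma'\cap B$ has length at least $1/2$. It therefore contains two points at distance at least $1/3$ from each other. In $B_1$, both graphs lie within distance $C\eps$ of the line through these points, and $|n'-n|\le C\eps$. For small $t_1$, the discs $D'^\pm:=B(y\pm\theta n'/3,\theta/10)$ are thus contained in $Q^\pm$.

We set $b'^\pm:=a^\pm(y)$ and $b':=b'^+-b'^-$. By \eqref{eq_U3}, we have $|b'|\ge|b|/2$ and $|\nabla a^\pm|\le C\delta|b|$. We apply \eqref{eq_cheb} with $s=\sqrt\theta$. For small $t_1$, on at least half of $D'^\pm$,
$$|u-b'^\pm|\le\sqrt\theta+C\theta\delta|b|\le C\sqrt\theta\,\delta|b'|,$$
where we used $\delta|b|\ge1$. We also have $\sqrt\theta\le2\sqrt\theta\,\delta|b'|$. If $\theta$ was chosen so that $C\sqrt\theta\le\theta^{\alpha/3}$, these two inequalities give (b) and the first part of (c). The second part of (c) follows from Step 1, since $|b'^+|+|b'^-|\le C(1+M)$.
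\end{proof}

\subsection{Proof of Theorem \texorpdfstring{\ref{thm_main}}{2.4}}

\begin{proof}
Let $\theta$, $\tau$, $t_0$, $t_1$ be as in Proposition \ref{prop_iteration}. In this proof, $C$ may also depend on $\alpha$.

\step{Step 1. There is no crack near the center of a sound disc.}
Let $B(x,r)$ be $t_0$-sound and let $y\in B(x,r/10)$. By induction, $B(y,\theta^kr)$ is $\tau^kt_0$-sound for all $k\ge1$. Hence $J_u$ has density $0$ at $y$. A rectifiable set of finite length has density $1$ at almost all of its points, so $\HH^1(J_u\cap B(x,r/10))=0$. In particular $x\notin K$.

\step{Step 2. Decay of the flatness.}
Let $x\in K$ and let $B(x,r)$ be $t_1$-split. For $y\in K\cap B(x,r/10)$, Step 1 rules out the second alternative in Proposition \ref{prop_iteration}(ii) at every scale. Thus $B(y,r_k)$ is $\tau^kt_1$-split for all $k\ge1$, where $r_k:=\theta^kr$. This gives \eqref{eq_morrey}. By \eqref{eq_holes}, we also have $\HH^1(J_u\cap B(y,r_k))\ge r_k/2$, and so
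\begin{equation}\label{eq_density}
\HH^1(J_u\cap B(y,s))\ge\theta s/2\quad\text{for all }y\in K\cap B(x,r/10),\ 0<s\le r/2.
\end{equation}

Now fix $y\in K\cap B(x,r/20)$ and $k\ge1$. Let $\Gamma_k$ be the graph associated with $B(y,r_k)$, and set $\eps_k:=(\tau^kt_1)^{1/100}\le(r_k/r)^\gamma$.

If $z\in K\cap B(y,r_k/4)$ and $s:=\dist(z,\Gamma_k)$, then $s\le r_k/2$ and $B(z,s)\subset B(y,r_k)\setminus\Gamma_k$. By (a) and \eqref{eq_density}, it follows that $s\le C\eps_kr_k$. Conversely, \eqref{eq_bilateral} shows that every point of $\Gamma_k\cap B(y,r_k/4)$ is within distance $C\eps_kr_k$ of $K$.

Since $\Gamma_k$ is $\eps_k$-Lipschitz, the bilateral flatness of $K$ in $B(y,s)$ is at most $C(s/r)^\gamma$. This holds for all $y\in K\cap B(x,r/20)$ and all $s\le\theta r/4$. A closed set with this property is a $C^{1,\gamma}$ curve near $x$; see \cite[Proposition 9.1]{DKT} or \cite[Lemma 6.4]{BIL}.

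\step{Step 3. Initialization.}
Theorem \ref{thm_ccs}, applied in squares disjoint from $K$, shows that $u\in H^1_{\rm loc}(\Omega\setminus K)$. By the usual density theorems \cite[Section 2.9]{AFP}, for $\HH^1$-almost every $x\in\Omega$,
\begin{equation}\label{eq_aezero}
\lim_{r\to0}\frac1r\int_{B(x,r)}\big(|e(u)|^2+|u|^2\big)=0.
\end{equation}

For almost every such $x\notin J_u$, we also have $\HH^1(J_u\cap B(x,r))=o(r)$. By Chebyshev's inequality, we can take $M^2=Cr^{-2}\int_{B(x,r)}|u|^2$ in Definition \ref{def_discs}, and then $rM^2\to0$. So $B(x,r)$ is $t_0$-sound for small $r$, and $x\notin K$ by Step 1. This proves $\HH^1(K\setminus J_u)=0$.

Finally, almost every $x\in J_u$ satisfies \eqref{eq_aezero} and lies on a $C^1$ curve $\Gamma$, with normal $\nu_u(x)$ at $x$, such that $\HH^1((J_u\setminus\Gamma)\cap B(x,r))=o(r)$. Let $b^\pm$ be the two one-sided approximate limits of $u$ at $x$. They are distinct, so all the conditions of Definition \ref{def_discs} hold with $t=t_1$ when $r$ is small.
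\end{proof}

\section{Applications}

\subsection{Existence of minimizers and an example}

\begin{proposition}\label{prop_existence}
Let $\Omega\subset\Omega'$ be bounded open sets, $u_0\in H^1(\Omega';\R^2)$, $g\in L^\infty(\Omega';\R^2)$ and $\kappa>0$. The functional $G(u,\Omega')+\kappa\int_{\Omega'}|u-g|^2$ attains its minimum among the admissible $u\in GSBD^2(\Omega')$ which equal $u_0$ in $\Omega'\setminus\Omega$. Every minimum point is a minimizer in $\Omega$ in the sense of Definition \ref{def_min}.
\end{proposition}

\begin{proof}
The function $u_0$ is admissible. By \cite[Theorem 11.3]{DM}, a minimizing sequence has a subsequence which converges almost everywhere to some $u\in GSBD^2(\Omega')$, with lower semicontinuity of the length of the jump set. Along this subsequence, $u_k\rightharpoonup u$ and $e(u_k)\rightharpoonup e(u)$ weakly in $L^2$. Hence \eqref{eq_adm} passes to the limit, and the two integral terms are lower semicontinuous.
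\end{proof}

The next example shows that a whole crack can slide under an arbitrarily large pressure.

\begin{proposition}\label{prop_example}
If $m$ is large enough (depending on $\C$), then for every $\lambda\ge0$ the function
$$u(x):=m\,\mathbf 1_{\{x_2>0\}}\,e_1-\lambda Sx$$
is a minimizer in $B_1$, with $\kappa=0$.
\end{proposition}

\begin{proof}
Let $v$ be a competitor, and set $u_0:=u+\lambda Sx$ and $v_0:=v+\lambda Sx$. Since $v_0-u_0$ has compact support and $\Div u_0=0$, we have $\int_{B_1}\tr e(v_0)=-\mu_v(B_1)$. Therefore
$$G(v,B_1)-G(u,B_1)=G(v_0,B_1)-2+2\lambda\mu_v(B_1),$$
and it suffices to show that $G(v_0,B_1)\ge2$.

Let $\xi^\pm:=(\pm1,1)/\sqrt2$. The lines with direction $\xi^\pm$ which cross the horizontal diameter have measure $\sqrt2$. Let $s_\pm$ be the measure of those which miss $J_{v_0}$. On almost every line of the latter kind, the integral of $|e(v_0)|^2$ is at least $m^2/4$. Hence $\int W(e(v_0))\ge C^{-1}m^2(s_++s_-)$. On the other hand, $|\nu\cdot\xi^+|+|\nu\cdot\xi^-|\le\sqrt2$ for every unit vector $\nu$. The area formula then gives $\sqrt2\,\HH^1(J_{v_0})\ge2\sqrt2-s_+-s_-$, and the claim follows for large $m$.
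\end{proof}

\subsection{Regularity of the contact pressure}

We now prove Theorem \ref{thm_min}. The key observation is that the equation obtained by moving the crack contains the pressure as a term of leading order. It gives more regularity than the contact problem on a fixed crack does.

\begin{proof}[Proof of Theorem \ref{thm_min}]
The set of points of $K$ near which (i), (ii) and (iii) hold is relatively open. By Theorem \ref{thm_main}, it is enough to show that it contains every $x_0\in K\cap J_u$ which is the center of a $t_1$-split disc. In this proof, constants may depend on $u$ and $x_0$.

We choose coordinates and a small square $R=I\times I$ centered at $x_0=0$, with $I=(-r_0,r_0)$, in which $K$ is the graph of a function $h\in C^{1,\gamma}(I)$. We arrange that $h(0)=h'(0)=0$ and $|h'|\le1/4$. We denote by $R^\pm$ the two sides of the graph, and by $\nu$ its upward normal. Jumps are regarded as functions of $x_1\in I$. By Korn's inequality, $u\in H^1(R^\pm)$. We set $\sigma:=\C e(u)$ and $F:=\kappa(u-g)\in L^4(R)$, so that $\dv\sigma=F$ in $R^\pm$.

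\step{Step 1. A gradient bound.}
Let $z$ be at distance $d>0$ from $K$. We apply the interior $W^{2,4}$ estimate in $B(z,d/2)$ to $u$ minus a rigid motion. By \eqref{eq_morrey},
\begin{equation}\label{eq_osc}
[\nabla u]_{C^{0,1/2}(B(z,d/4))}\le Cd^{\gamma-1}.
\end{equation}
Summing the oscillations of $\nabla u$ along a vertical segment, we get
\begin{equation}\label{eq_grad}
|\nabla u(z)|\le Cd^{\gamma-1/2}.
\end{equation}
After reducing $r_0$, these estimates hold throughout $R$. So $u$ is $C^{0,1/2}$ up to $K$ on each side, $F$ is bounded, and the total variation of $u$ on vertical segments is uniformly bounded. Since $0\in J_u$, we may also assume that $[u]\ne0$ on $I$.

\step{Step 2. The pressure is a measure.}
Let $\mathcal V$ be the space of fields $\varphi$, compactly supported in $R$, whose restrictions to $R^\pm$ belong to $H^1(R^\pm)\cap C(\overline{R^\pm})$. We set
$$N\varphi:=[\varphi_2]-h'[\varphi_1],\qquad\ell(\varphi):=\int_R\big(\sigma:e(\varphi)+F\cdot\varphi\big)\,dx.$$
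The function $u+s\varphi$ is admissible if and only if $Nu+sN\varphi\ge0$. In particular $Nu\ge0$, and minimality gives $\ell(\varphi)\ge0$ whenever $N\varphi\ge0$.

Thus $\ell$ induces a positive linear functional on $N(\mathcal V)$, a space which lies between $C_c^\infty(I)$ and $C_c(I)$. Hence there is a nonnegative Radon measure $\lambda$ on $I$ such that
\begin{equation}\label{eq_lambda}
\ell(\varphi)=\int_IN\varphi\,d\lambda\quad\text{for all }\varphi\in\mathcal V.
\end{equation}
For $\zeta\in C_c^\infty(R)$, the function $u+s\zeta u$ is admissible for small $s$ of either sign. Therefore $\ell(\zeta u)=0$, which means that
\begin{equation}\label{eq_compl}
(Nu)\,\lambda=0.
\end{equation}

\step{Step 3. Moving the crack.}
Fix $\chi\in C_c^\infty(I)$ equal to $1$ on $[-r_0/2,r_0/2]$, and let $\zeta\in C_c^\infty(I)$. For small $s$, we define
$$\Psi_s(x):=x+s\zeta(x_1)\chi(x_2)e_2,\qquad\varphi:=\zeta'(x_1)\chi(x_2)\,u_1e_2,\qquad v_s:=(u+s\varphi)\circ\Psi_s^{-1}.$$
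The function $v_s$ jumps across the graph of $h+s\zeta$, and its opening there is
$$[u_2]+s\zeta'[u_1]-(h'+s\zeta')[u_1]=Nu\ge0.$$
So $v_s$ is a competitor for both signs of $s$.

At $s=0$, the derivative of the length is $\int_I\zeta'A$, where $A:=h'/\sqrt{1+h'^2}$. The derivative of the elastic energy is
$$\int_RT\cdot\nabla(\zeta\chi)+2\int_R\sigma:e(\varphi),\qquad\text{where}\quad T:=W(e(u))\,e_2-2\sigma\,\partial_2u.$$
By Step 1, $\int_R|u\circ\Psi_s^{-1}-u|\le C|s|\int_I|\zeta|$. The fidelity term therefore changes by
$$2s\int_RF\cdot\varphi+O\Big(|s|\int_I|\zeta|\Big)+o(s).$$
Since $N\varphi=\zeta'[u_1]$, minimality and \eqref{eq_lambda} give
\begin{equation}\label{eq_shape}
\left|\int_I\zeta'A\,dx_1+2\int_I\zeta'[u_1]\,d\lambda+\int_RT\cdot\nabla(\zeta\chi)\,dx\right|\le C\int_I|\zeta|.
\end{equation}

\step{Step 4. The pressure is H\"older continuous.}
Let $\Pi(x_1):=\int_IT_1(x_1,x_2)\chi(x_2)\,dx_2$. As $T$ is bounded where $\chi'\ne0$, inequality \eqref{eq_shape} says that the measure $A+2[u_1]\lambda+\Pi$ is a Lipschitz function.

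We claim that $\Pi\in C^{0,2\gamma}$. Let $|x_1-x_1'|=s$, and split the integral according to the distance $d$ to $K$. By \eqref{eq_grad}, the region $d\le10s$ contributes at most $Cs^{2\gamma}$ to $|\Pi(x_1)-\Pi(x_1')|$. By \eqref{eq_osc} and \eqref{eq_grad}, the remaining region contributes at most $Cs^{1/2}\int_s^\infty d^{2\gamma-3/2}\,dd\le Cs^{2\gamma}$. This proves the claim, and so $[u_1]\lambda\in C^{0,\gamma}$.

There are now two cases. If $Nu(0)>0$, then $\lambda=0$ near $0$ by \eqref{eq_compl}. If $Nu(0)=0$, then $[u_2](0)=0$, and so $[u_1]\ne0$ near $0$. In both cases $\lambda$ is a $C^{0,\gamma}$ function near $0$. Equation \eqref{eq_lambda} now means that $\sigma\nu=-\lambda\nu$ on both sides of $K$. By \ref{F_ell}, $u$ is $C^{1,\gamma}$ up to $K$ on each side, near $0$.

\step{Step 5. Conclusion.}
From now on, $\zeta$ is supported near $0$. On the support of $\zeta\chi$, the field $T$ is continuous up to $K$ on each side, and $\dv T=-2F\cdot\partial_2u$ is bounded in $R^\pm$. By the divergence theorem, the third integral in \eqref{eq_shape} is at most $C\int_I|\zeta|$ in absolute value. Hence
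$$Y:=A+2[u_1]\lambda\quad\text{is Lipschitz near }0.$$
If $Nu(0)>0$, then $A=Y$ near $0$.

Suppose that $Nu(0)=0$ and $[u_1]>0$. The function $Y':=[u_2]/|[u]|$ is of class $C^1$ near $0$. The condition $Nu\ge0$ is equivalent to $A\le Y'$, and the condition $\lambda\ge0$ is equivalent to $A\le Y$. By \eqref{eq_compl}, at each point one of these two inequalities is an equality. Therefore
\begin{equation}\label{eq_min}
A=\min(Y,Y').
\end{equation}
If instead $[u_1]<0$, the same argument gives $A=\max(Y,-Y')$.

In all cases $A$ is Lipschitz near $0$, so $h\in C^{1,1}$. The function $\lambda$ either vanishes or equals $(Y-A)/(2[u_1])$, so it is Lipschitz as well. A last application of \ref{F_ell} shows that $u$ is $C^{1,\beta}$ up to $K$ for every $\beta<1$.
\end{proof}

\begin{remark}
In view of \eqref{eq_min}, we expect that the curvature can jump at the end of a contact zone, in which case $C^{1,1}$ would be optimal. We have not constructed such an example.
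\end{remark}

\appendix

\section{An auxiliary lemma about curves}

The following lemma produces the crack of our competitor.

\begin{lemma}\label{lem_curve}
Let $l>0$ and $\Delta:=\{x:0\le x_1\le l,\ |x_2|\le\frac1{10}\min(x_1,l-x_1)\}$. Let $b\in\R^2\setminus\{0\}$ and $\eta\in(0,1/100)$, and let $d:\Delta\to\R^2$ be a continuous map with $|d-b|\le\eta|b|$. Then there is $h\in C^1([0,l])$, with $h(0)=h(l)=0$ and $|h'|\le8\eta$, such that the function
$$s\mapsto d_2(s,h(s))-h'(s)\,d_1(s,h(s))$$
is either constant or nowhere zero.
\end{lemma}

\begin{proof}
If $|b_1|<|b|/2$, then $d_2$ does not vanish, and we take $h=0$.

Otherwise, $d_1$ has a constant sign and $|d_1|\ge|b|/4$. Let $\mathcal X$ be the set of $8\eta$-Lipschitz functions on $[0,l]$ which vanish at both ends. It is a convex compact subset of $C([0,l])$, and the graphs of its elements lie in $\Delta$. For $h\in\mathcal X$, with $d$ evaluated at $(s,h(s))$, we set
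$$m(h):=\Big(\int_0^l\frac{ds}{d_1}\Big)^{-1}\int_0^l\frac{d_2}{d_1}\,ds,\qquad\Phi h(x):=\int_0^x\frac{d_2-m(h)}{d_1}\,ds.$$
The number $m(h)$ is a weighted average of $d_2$, so $|d_2-m(h)|\le2\eta|b|$. It follows that $|(\Phi h)'|\le8\eta$, and by the choice of $m(h)$ we have $\Phi h(0)=\Phi h(l)=0$. Thus $\Phi$ maps $\mathcal X$ continuously into itself, and Schauder's theorem gives a fixed point $h$. This function is $C^1$ and satisfies $d_2-h'd_1=m(h)$.
\end{proof}

\end{document}
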